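# Global-in-time validity of the Boltzmann equation for a Rayleigh gas with annihilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tagged particle in a three-dimensional ideal gas of hard spheres of the same mass, each of which annihilates it with probability $\alpha$. We prove that, in the Boltzmann–Grad limit, its density converges in $L^1$ to the solution of the linear Boltzmann equation with annihilation uniformly for all times $t\ge0$ and all $\alpha\in[0,1]$. In particular the kinetic and diffusive limits commute, and the diffusion coefficient of the particle system converges to its Green–Kubo value. The main step shows that the deterministic dynamics leaves any set of histories of small probability $p$ within $p^{-o(1)}$ mean free times.

## 1. Introduction

The kinetic equation of the ideal Rayleigh gas with annihilation is
$$\partial_tf+v\cdot\nabla_xf+\alpha\lambda(v)f=(1-\alpha)\mathcal Lf.\tag{1.1}$$
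Here $\mathcal M$ is the standard Maxwellian, $\lambda(v)=\pi\int|v-v_1|\mathcal M(v_1)\,dv_1$, and
$$\mathcal Lf(v)=\iint[(v-v_1)\cdot n]_+\big(\mathcal M(v_1')f(v')-\mathcal M(v_1)f(v)\big)\,dv_1\,dn .$$

For $\alpha=0$ and bounded times, derivations from particle systems go back to [2, 20]; see also [17]. Nota, Winter and Lods [18] introduced annihilation, and proved convergence up to a small negative power of the obstacle radius $\varepsilon$. Matthies and Syntaka [16] obtained algebraic times by another method. For the Lorentz gas, Lutsko and Tóth [14] reached times $o(\varepsilon^{-2}|\log\varepsilon|^{-2})$. For interacting backgrounds, the times in [3, 8] diverge more slowly than any power. In all these results the time horizon is tied to $\varepsilon$. The problem without a scaling limit has been studied in one dimension [21] and for a confined particle [7].

We remove the time restriction from the theorem of [18].

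At fixed $\varepsilon$, recollisions occur at a positive rate, so they cannot be discarded. Moreover, during a time $t$ the system visits states of probability $1/t$. In these the particle may carry an energy of order $\log t$, or be surrounded by about $\log t/\log\log t$ obstacles that it has already met. If such states were long-lived, the motion could be superdiffusive. We show that they are not.

We use Gallavotti's description of the law of a trajectory [10], and the idea of recoupling after each mismatch, as in [14]. The limit theorem rests on the criterion of Maxwell and Woodroofe [15], in the form given by Peligrad and Utev [19]. The escape from rare states combines four known tools:

- the moment-of-inertia identity for hard spheres [11];
- the collision bound of Burago, Ferleger and Kononenko [4];
- the principle that small entropy production forces local Gibbs behaviour [9];
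- an exponential identity of Jarzynski type [12].

Section 2 states the results. Section 3 reduces them to an escape estimate, which is proved in Section 4. Section 5 discusses consequences and limitations.

## 2. The model and main results

The tagged point particle has initial density $f_0$, an arbitrary probability density on $\mathbb R^3\times\mathbb R^3$. Given its position $x_0$, the obstacles form a Poisson process of intensity $\varepsilon^{-2}dx\,\mathcal M(w)dw$ on $|x-x_0|>\varepsilon$. They have radius $\varepsilon$ and unit mass, like the mass of the particle, and do not interact with each other. Each is annihilating with probability $\alpha$, independently.

On contact with an annihilating obstacle, the particle is removed. Otherwise the two bodies exchange the normal components of their velocities. Let $f_\varepsilon(t)$ be the density of the surviving particle, and $f$ the solution of (1.1) with datum $f_0$.

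**Theorem 2.1.**
$$\lim_{\varepsilon\to0}\ \sup_{\alpha\in[0,1]}\ \sup_{t\ge0}\ \|f_\varepsilon(t)-f(t)\|_{L^1(\mathbb R^6)}=0 .$$

The *Boltzmann process* is the velocity jump process with generator $\mathcal L^*$, together with its position. The operator $\mathcal L^*$ has a spectral gap in $L^2(\mathcal M)$ [13]. Put
$$\bar\lambda=\int\lambda\mathcal M,\qquad D=\tfrac13\int v\cdot(-\mathcal L^*)^{-1}v\;\mathcal M(v)\,dv,$$
and let $g_t$ be the centred Gaussian density with covariance $2Dt\,I$.

**Theorem 2.2.** If $\varepsilon\to0$ and $t\to\infty$, with no relation between them, then
$$\sup_\alpha\big\|f_\varepsilon(t)-e^{-\alpha\bar\lambda t}g_t(x)\mathcal M(v)\big\|_{L^1}\to0.\tag{2.1}$$
Moreover, let $X(t)$ be the displacement for $\alpha=0$ and a Maxwellian initial velocity. For small $\varepsilon$ the limit $D_\varepsilon=\lim_{t\to\infty}\mathbb E|X(t)|^2/6t$ exists, and $D_\varepsilon\to D$ as $\varepsilon\to0$.

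## 3. From the particle system to the Boltzmann equation

### 3.1 Preliminaries

We measure lengths and times in units of $\varepsilon$. We regard the particle as a *ball* of radius $1$, and the obstacles as points of density $\varepsilon$, called *atoms*. The *gap* of an atom is its distance from the surface of the ball. Annihilation is ignored until §3.3.

A configuration $\omega$ consists of the velocity $V$ of the ball and the atoms, with positions taken relative to the ball. Under the equilibrium measure $\mathbb P$, the velocity $V$ is Maxwellian and the atoms are Poisson. As in [18], we use the standard fact that the flow $\Phi_t$ exists almost surely, preserves $\mathbb P$ and is reversible (cf. [1, 6]). Put $Q(t)=\int_0^tV$, so that $X(t)=\varepsilon Q(t/\varepsilon)$.

We identify a free atom with its line $t\mapsto y+tw$. Lines carry the measure $m=\varepsilon\,dy\,\mathcal M(w)dw$. They enter the ball at the normal $n$ with flux $\varepsilon[(V-w)\cdot n]_+\mathcal M(w)\,dw\,dn\,dt$.

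Let $\mathcal F_t$ be generated by the velocity and all collision data up to time $t$. Atoms that have already collided are *old*, and the others are *fresh*. Lines that have met the ball in the past form the *shadow*.

Given $\mathcal F_t$, the fresh atoms are Poisson with intensity $m$ outside the shadow. So first collisions arrive at the flux rate restricted to unshadowed lines. Reversing time gives
$$\mathbb E\exp\Big(\sum_{\rm old}g-\int_{\rm shadow}(e^g-1)\,dm\Big)\le1\tag{3.1}$$
for any $g\ge0$ depending on the line, on $V(0)$, and on the *age*, that is, the time since the last contact. We also use Mecke's formula for Poisson processes.

**Lemma 3.1.** Let $c$ be a Lipschitz path in $\mathbb R^k$, $k\in\{2,3\}$. Let $b\ge1$, $0\le\varphi\le1$ and $\varphi(w)|w|\le a$. For an interval $I$ with left end $t_0>0$,
$$\int\varphi(w)\mathbf 1_{\{\exists t\in I:\,|tw-c(t)|\le b\}}dw\le Cb^kt_0^{-k}+Cb^{k-1}\!\int_I(a+|\dot c|)\,t^{-k}dt.\tag{3.2}$$
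In $\mathbb R^3$, consider the lines that cross the unit sphere around $c(s)$ for some $s\in I$, and around $\tilde c(t)$ for some $t\in J$. Their $m$-measure, even with the weight $e^{|w|^2/4}$, is at most
$$C\varepsilon\int_I\!\int_J(1+|\dot c(s)|)(1+|\dot{\tilde c}(t)|)\,|t-s|^{-3}dt\,ds.\tag{3.3}$$
If the second condition is instead to lie in a given ball of radius $b$ at time $t$, the bound is
$$C\varepsilon b^3\int_I(1+|\dot c|)\,|t-s|^{-3}ds.\tag{3.4}$$

*Proof.* In (3.2), either the condition holds at $t_0$, or $w=(c(t)+bn)/t$ for some $t$ and some unit vector $n$. This map has Jacobian $b^{k-1}t^{-k}|(\dot c-w)\cdot n|$. For (3.3) and (3.4), parametrize the lines by the flux at time $s$ and integrate over $w$ in the same way. ∎

We use a large parameter $N\ge20\log(1/\varepsilon)$, and put
$$R=N/\varepsilon,\qquad L=\log R,\qquad S=C_0\sqrt N .$$
An event is *negligible* if its probability is at most $e^{-10N}$. Stationarity and the Gaussian tails of the collision flux show that, outside a negligible event,
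$$|V(t)|^2\le C\big(N+\log(2+|t|)\big)\quad\text{for all }t.$$
The same bound holds, with $|t|+|x|$ inside the logarithm, for every atom at distance $|x|$ at an integer time $t$. We call such configurations *typical*. For suitable $C_0$, their speeds are at most $S$ at times and distances up to $e^N$. The logarithm is harmless in all the integrals below.

For a typical past and $b\ge1$, the flux formula (for ages up to $2b$) and (3.4) (for larger ages) give
$$\int_{\rm shadow}e^{|w|^2/8}\,\mathbf 1_{\{\text{the line comes within }b\text{ of }0\text{ during }[0,b]\}}\,dm\le C\varepsilon Sb.\tag{3.5}$$

Finally, adding $u$ to all velocities turns $Q(t)$ into $Q(t)+tu$. Let $\mathcal N_t$ count the atoms met in $[0,t]$, and let $Z_t$ be $V(0)$ plus the compensated sum of their incoming velocities. Then $\mathbb E Z_t=0$ and $\mathbb E|Z_t|^2\le C(1+\varepsilon t)$. By Girsanov's formula, for $|u|\le1$ the boosted law of the history on $[0,t]$ has a density $D_u$ satisfying
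$$\log D_u\ge u\cdot Z_t-C|u|^2\Big(1+\mathcal N_t+\varepsilon\int_0^t(1+|V|)\Big).\tag{3.6}$$

### 3.2 Strategy

The theorems follow from a short-time estimate and a bound on the memory of the process.

**Lemma 3.2.** The mean number of collisions with old atoms in $[0,s/\varepsilon]$ is at most $C\varepsilon^{2/5}s$. The same bound holds for the mean total variation distance between the conditional law of the history on this interval, given $\mathcal F_0$, and the Boltzmann process started from $V(0)$.

*Proof.* By Mecke's formula, the rate $\beta$ of collisions with old atoms equals the mean flux of shadowed lines. A line entering at time $0$ can be shadowed at an age less than $\ell$ only if the ball has had a collision in $[-\ell,0]$. Cauchy–Schwarz and (3.3) give
$$\beta\le C\varepsilon\big((\varepsilon\ell)^{1/2}+\ell^{-2}\big).$$
Take $\ell=\varepsilon^{-1/5}$. On histories without collisions with old atoms, the true density is at most the Boltzmann density times the exponential of the integrated shadowed flux. So the mean distance is at most $2\beta s/\varepsilon$. ∎

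**Proposition 3.3.** For every $\delta>0$ and all small $\varepsilon$,
$$\|\mathbb E[X(t)\mid\mathcal F_0]\|_2\le\big((1+t)/\varepsilon\big)^\delta\qquad\text{for all }t\ge0 .$$

We use the following result of [19]. For a stationary, adapted, centred sequence $Y_k$ with partial sums $\Sigma_n$,
$$\|\Sigma_n\|_2\le C\sqrt n\Big(\|Y_1\|_2+\sum_{j\ge1}j^{-3/2}\|\mathbb E[\Sigma_j\mid\mathcal F_0]\|_2\Big).\tag{3.7}$$
If the series converges, then $\mathbb E|\Sigma_n|^2/n$ has a limit.

### 3.3 Proof of Theorems 2.1 and 2.2

In this subsection time is measured in the units of (1.1). Annihilation multiplies the weight of an elastic trajectory by $(1-\alpha)^{\mathcal N}$, where $\mathcal N$ is the number of distinct atoms met. Lemma 3.2 therefore proves Theorem 2.1 for $t\le\varepsilon^{-1/4}$, first for $f_0\le C(x)\mathcal M(v)$ with $C(\cdot)$ integrable, and then by approximation.

It suffices to prove (2.1) when $t\ge\varepsilon^{-1/4}$. Indeed, the case $t=\varepsilon^{-1/4}$ then gives the same asymptotics for $f$ as $t\to\infty$, and both statements follow. By conditioning and approximation, we may start the particle at the origin with velocity density $a\mathcal M$, where $a$ is bounded and Lipschitz.

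*Step 1: weak convergence.* Let $s=\varepsilon^{-1/20}$. Let $X_k$ be the increment over the $k$-th block of length $s$, and $Y_k$ its conditional mean given the past of that block. Proposition 3.3 with small $\delta$, together with (3.7), gives
$$\|Y_1+\dots+Y_n\|_2=o(\sqrt{ns})\quad\text{uniformly in }n.$$

For the Boltzmann process, the spectral gap shows that the conditional covariance of $X_1$ is $2Ds\,I+o(s)$ in $L^1$, and that $|X_1|^2/s$ is uniformly integrable. Both facts pass to the particle system, because by Lemma 3.2 the error in second moments is $O\big(s^2(\varepsilon^{2/5}s)^{1/2}\big)=o(s)$.

The martingale central limit theorem applies to $X_k-Y_k$, also under the weight $a(V(0))$. It gives $X(t)/\sqrt t\Rightarrow g_1$. The same decomposition and (3.7) give the assertions about $D_\varepsilon$.

*Step 2: annihilation.* The number of collisions in a block has mean $\bar\lambda s$. Divided by $s$, it tends to $\bar\lambda$ in probability by Lemma 3.2, hence in $L^1$. Repeated collisions contribute $o(t)$. So $\mathcal N/t\to\bar\lambda$ in probability, and
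$$\sup_\alpha\big|(1-\alpha)^{\mathcal N}-e^{-\alpha\bar\lambda t}\big|\to0\quad\text{in probability}.$$
We may now take $\alpha=0$.

*Step 3: convergence in $L^1$.* Let $b$ be bounded and Lipschitz. Consider the law of $X(t)/\sqrt t$ weighted by $a(V(0))\,b(V(t))$. Apply Lemma 3.2 to a final interval of large fixed length. With Step 1, this shows that the weighted law converges weakly to $(\int b\mathcal M)\,g_1$.

A boost by $y/\sqrt t$ translates $X(t)/\sqrt t$ by $y$. By (3.6) and Pinsker's inequality, it changes the weighted law by $O(|y|)$ in total variation. The weak convergence therefore holds in $L^1$.

Fix $s_0$ large. For the Boltzmann process started from $v$, the displacement and velocity at time $s_0$ have a density $k(v;y,v')$ on the event of at least two collisions. This event has mean probability close to $1$. Approximate $k$ in $L^1(\mathcal M\,dv\,dy\,dv')$ by finite sums $\sum b_i(v)c_i(y,v')$ with $b_i$ bounded and Lipschitz.

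Apply Lemma 3.2 on $[t-s_0,t]$, and the preceding paragraph at time $t-s_0$. Then $f_\varepsilon(t)$ is close in $L^1$ to $g_t(x)\iint\mathcal M(v)k(v;y,v')\,dv\,dy$. By stationarity this is close to $g_t\mathcal M$. ∎

### 3.4 Restarting the process: proof of Proposition 3.3

We return to microscopic units. Fix a small $\delta$, put $\Theta=\delta R$, and let $R^{0.6}\le\tau\le\Theta/3$. Let $\Pi$ be $\mathbb P$ conditioned on $|V|\le1$ and on no collision in $[-1,0]$. It is isotropic, and $\Pi\le C\mathbb P$.

**Definition 3.4.** Given $|V(0)|\le1$, the *launch law* $\Lambda$ describes the following path.

1. The ball keeps its velocity until a time $t_a$, uniform in $[0,\tau]$.
2. It moves with a velocity $v$, uniform in the unit ball, until a time $t_b$, uniform in $[\Theta,2\Theta]$.
3. It moves with velocity $V_0$ until $t_c=t_b+\tau$.
4. It then follows a trajectory $Q'$ of law $\Pi$ with initial velocity $V_0$.

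The variables $t_a,v,t_b,Q'$ are independent. Each of the two jumps is produced by an atom whose tangential velocity is an independent standard Gaussian. The path up to time $2\tau$ is the *test path*.

**Lemma 3.5.** There is an event $G$ for $Q'$, with $\Pi(G)\ge0.99$, such that every line $z$ with velocity $w$ satisfies
$$p(z):=\Lambda\big(G,\ \text{the ball meets }z\text{ after time }2\tau\big)\le C(1+|w|)/(\delta N).$$

*Proof.* Put $t_k=2^k\Theta^2$. Let $G$ be the event that
$$\mathcal N_t+\int_0^t(1+|V|)\le Kt\ \text{ for all }t\ge1,\qquad|Z_{t_k}|\le K(1+k)^{2/3}\sqrt{t_k}\ \text{ for all }k\ge0 .$$
The maximal ergodic theorem and Chebyshev's inequality give $\Pi(G)\ge0.99$ for a large absolute constant $K$.

On the second leg, (3.2) bounds the probability by $C(1+|w|)\tau^{-2}$. After $t_b$, the path contains an independent offset, uniform in a ball of radius at least $\Theta/2$. Up to time $t_c+\Theta^2$ its length relative to $z$ is at most $C(1+|w|)\Theta^2$. This part contributes $C(1+|w|)/\Theta$.

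For the window $[t_{k-1},t_k]$ of $Q'$, replace $\Pi$ by $C\mathbb P$ and boost by $u$, with $|u|\le t_k^{-1/2}$. On $G$, (3.6) gives $D_u\ge e^{-C(1+k)^{2/3}}$. By (3.2), the set of $u$ for which the boosted path meets $z$ in this window has measure at most $C(1+|w|)t_k^{-2}$. Averaging over $u$ bounds the contribution by $Ce^{C(1+k)^{2/3}}(1+|w|)t_k^{-1/2}$. Sum over $k$. ∎

**Definition 3.6.** A past is *clean* if:

- **(C1)** it is typical, $|V(0)|\le1$, and there is no collision in $[-\tau,0]$;
- **(C2)** with $\Lambda$-probability at least $0.99$, no old atom meets the test path;
- **(C3)** $\sum_{\rm old}p(z)\le0.01$.

The event that (C1) holds and (C3) fails is negligible. To see this, apply (3.1) with $g=10^4Np$ on ages at least $\tau$. Since $g\le C_\delta(1+|w|)$, estimate (3.3) bounds the compensator by $C_\delta N\varepsilon S/\tau=o(N)$.

**Proposition 3.7 (escape from rare pasts).** Let $\delta>0$, let $\varepsilon$ be small enough, and let $N\ge20\log(1/\varepsilon)$. There are $T\le e^{\delta N}/\varepsilon$ and $\tau$ as above, with $\varepsilon\tau\ge e^{-\delta N}$, such that
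$$\frac1T\int_0^T\mathbb P(\text{the past at time }t\text{ is clean}\mid\mathcal A)\,dt\ge e^{-\delta N}$$
for every $\mathcal A\in\mathcal F_0$ with $\mathbb P(\mathcal A)\ge e^{-N}$.

The proof occupies Section 4.

*Proof of Proposition 3.3.* Let $n\ge1/\varepsilon$ and $N=20\log n$. Put
$$U(\omega)=\sup_{t\le n}\big|\mathbb E[Q(t)\mid\mathcal F_0]\big|,$$
and let $x$ be the smallest number with $\mathbb P(U>x)\le e^{-N/2}$.

*Coupling.* Given a clean past, a $\Lambda$-path has a *conflict* in any of these cases:

- an old atom hits it;
- one of the two launching atoms meets it at another time, past or future;
- after $t_c$ it is hit by an atom of the $\Pi$-configuration lying in the true shadow.

The first case has probability at most $0.03$. In the second, the two contacts are at least $\tau$ apart. Projecting orthogonally to the normal and using (3.2) with $k=2$ gives the bound $CS/\tau$. The third has probability at most $C\varepsilon(1+S/\tau)$ by (3.3). So the total is at most $1/10$.

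Fresh atoms change a velocity $v$ into $v'$ at rate
$$\varepsilon\,(2\pi)^{-1/2}|v-v'|^{-1}e^{-(v'\cdot n)^2/2}\,dv',\qquad n=\frac{v-v'}{|v-v'|},\tag{3.8}$$
with Gaussian tangential velocity, subject to the shadow. Hence the true law up to $t_c$ dominates $e^{-C\delta N}\Lambda$, restricted to paths with no conflict before $t_c$. With an auxiliary coin we define a *successful launch* having exactly this law.

After a success, complete the fresh atoms to a $\Pi$-configuration by adding independent Poisson lines in the shadow. The true ball then follows $Q'$ until the first conflict. The added lines do not affect its conditional law afterwards.

*Time spent uncoupled.* Divide time into blocks of length $T'=\lceil T+3\Theta\rceil$. In each block that starts uncoupled, choose a uniform time among its first $T$ units, and attempt a launch if the past is clean. By Proposition 3.7, this succeeds with conditional probability at least $e^{-C\delta N}$, unless the past at the start of the block lies in a fixed set of probability at most $e^{-N}$.

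A success is never followed by a conflict with probability at least $8/9$. So the mean number of successes is at most $9/8$. The uncoupled periods therefore contribute at most $CST'e^{C\delta N}$ to $U$, apart from a term caused by the exceptional set and by atypical speeds. That term has mean at most $n^3e^{-N}\le e^{-N/2}$.

*Coupled periods.* Since $Q'$ is centred, its mean displacement before the conflict is minus its mean displacement after it. Here a conflict before $t_c$ is counted at $t_c$. Pass to the next integer time of $Q'$. The remaining conditional displacement is bounded by $U$, evaluated on the past of $Q'$.

Values $U>x$ contribute at most $Cn\|U\|_2e^{-N/4}\le1$, because $\Pi\le C\mathbb P$ and $\|U\|_2\le Cn$. So each success contributes at most $\frac{10}9(x/10+CS)$.

Thus $U\le CST'e^{C\delta N}+x/8$ outside a set of probability $e^{-N/2}$. It follows that $x\le e^{C\delta N}/\varepsilon$. Since $\|U\|_4\le Cn$, we obtain $\|U\|_2\le n^{C\delta}/\varepsilon$, and $\delta$ is arbitrary. ∎

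## 4. Control of the non-Markovian pathologies: proof of Proposition 3.7

Choose $\gamma$ much smaller than $\delta$, then $A$ large depending on $\gamma$, and finally $\varepsilon$ small. Constants $C$ do not depend on $\gamma$ or $A$.

We use the following case of [4]. Consider a Euclidean billiard outside $j$ convex sets $B_i$ with nonempty intersection. Suppose that
$$\max_{i\in I}\operatorname{dist}(x,B_i)\ge c\,\operatorname{dist}\Big(x,\bigcap_{i\in I}B_i\Big)\quad\text{for all }I\text{ and }x.$$
Then the number of collisions is bounded in terms of $j$ and $c$ only. For the ball and $j$ atoms, the hypothesis holds with $c=(2j)^{-1/2}$, as one sees by moving only the atoms. Consequently:

**(B)** Any time interval in which only $j$ atoms collide contains a collision-free subinterval of relative length at least $c(j)>0$.

To *suppress* fresh atoms means to condition on their absence from a set of lines. This costs the factor $e^{-m(\text{set})}$.

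### 4.1 The case $N\le A\log(1/\varepsilon)$

Take $T=1/\varepsilon$ and $\tau=\varepsilon^{-1+\gamma}$. Let $j(a)$ count the old atoms whose lines come within $\varepsilon^{-1+a}$ of the origin during $[0,\varepsilon^{-1+a}]$. For a line, let $a_*$ be the supremum of such $a\in(0,1)$. Use (3.1) and (3.5) with $g=\frac12a_*\log(1/\varepsilon)$. Outside a negligible event, $\int_0^1j(a)\,da\le CA$.

Since $\int da/a$ diverges at $0$, there is $a\in[a_0(\gamma,A),\gamma/2]$ with $a(j+1)\le\gamma$, where $j=j(a)$. In particular $j$ is bounded.

Put $\iota=\exp(-\sqrt{\log(1/\varepsilon)})$ and $W_k=\varepsilon^{-1+a}\iota^{k+1}$. We discard the $j$ atoms one at a time. Stage $k$ lasts at most $W_k$. All fresh arrivals other than those specified are suppressed, at a total cost $1-o(1)$. All speeds are $O(S)$, so an atom at distance $W_{k+1}/\sqrt\iota$ at the end of stage $k$ plays no further part.

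By (B), stage $k$ contains a free flight of length $cW_k$. If a remaining atom has relative speed at least $\iota^{1/4}$ during this flight, it can be discarded.

Otherwise we kick the ball during the middle third of the flight. Let $u$ be the velocity of the ball, and $n_1$ the direction of one remaining atom. Use a fresh atom such that:

- its normal $n$ satisfies $|n\cdot u|\le1$ and $|n\cdot n_1|\le1/10$;
- its relative normal velocity lies in $[-2,-1]$;
- its relative tangential speed is $\xi\ge\xi_0$, where $\xi_0=\xi_0(j)$ is large;
- its speed is at most $C\xi_0$.

Only a fraction $o(1)$ of these lines is shadowed, by (3.2). So the kick has probability at least $\varepsilon^{2a}$.

Work in the frame $u$, with the origin at the centre of the ball at the time of the kick. Suppose that the ball keeps a speed below $10$. The distance of the new atom from the origin satisfies $|x|^2\ge1-4t+\xi^2t^2/2$. Its collisions are thus confined to a time $C\xi^{-2}$.

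During that time, $n\cdot w=x\cdot w+O(1/\xi)$ at each contact, and $x\cdot w$ increases from a value at least $-2$. So the new atom gives away energy at most $3$. This confirms the speed bound.

The new atom therefore leaves, having transferred a momentum $-Jn+O(1/\xi)$ with $1\le J\le C$. Meanwhile the chosen remaining atom has been pushed only along $n_1$, up to $O(1/\xi)$. Its velocity differs from that of the centre of mass by at least $c/(j+1)$. The relative energy is conserved afterwards. So in the next free flight given by (B), some remaining atom has relative speed bounded below, and we discard it together with the new atom.

When no atom remains, wait for a time $\tau$. Within the next $\tau$ units, bring $V$ into the unit ball with one fresh atom of tangential speed in $[3,4]$. By (3.8) and (3.2), this has probability at least $c\varepsilon\tau/S$. That atom can never meet a path of speed at most $1$ again.

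After a further free flight of length $\tau$, the kinematic conditions in (C1) and (C2) hold for $\tau$ units of time. The whole event has probability at least $\varepsilon^{4\gamma}$. Removing the negligible events, the average in Proposition 3.7 is at least $\varepsilon^{6\gamma}\ge e^{-\delta N}$. ∎

### 4.2 Cooling the old atoms

From now on $N>A\log(1/\varepsilon)$, $T=e^{\delta N}$ and $\tau=R^{0.6}$. We write $o(N)$ for quantities whose ratio to $N$ tends to $0$ as $A\to\infty$ and $\varepsilon\to0$, with $\gamma$ fixed. Then $L=o(N)$, so powers of $R$ are $e^{o(N)}$. Set
$$K=\gamma^{-1/2},\qquad\sigma_0=K\sqrt L,\qquad\mathfrak g=e^{-5\gamma N},$$
$$F=\frac{\mathbf 1_{\mathcal A}}{\mathbb P(\mathcal A)},\qquad\bar F=\frac1T\int_0^TF\circ\Phi_{-t}\,dt .$$
The density $\bar F$ is $\mathcal F_0$-measurable and bounded by $e^N$. It satisfies
$$\|\bar F\circ\Phi_s-\bar F\|_1\le2|s|/T.\tag{4.1}$$
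We must show that $\bar F\,\mathbb P$ gives mass at least $e^{-\delta N}$ to the clean pasts.

**Lemma 4.1.** There are $t_1\le R$ and a measure $\nu\le(\bar F\circ\Phi_{-t_1})\,\mathbb P$, of mass at least $e^{-C\gamma N}$, with the following structure. There is a set of *special* atoms containing all the old ones. Given these and the past, the other atoms are Poisson with intensity $m$ on some set of lines. Moreover:

- **(a)** Special atoms have gap at least $\mathfrak g$.
- **(b)** Special atoms that come within $R^{0.61}$ of the origin during $[0,R^{0.61}]$ have speeds at most $CS$, and satisfy $\sum(1+|w|^2)\le CNR^{0.12}$.
- **(c)** There is $u$ with $|u|\le C\sigma_0$ such that the following holds whenever $|\bar u-u|\le1$. At most $CN/L$ special atoms come within $L+2$ of the path $t\bar u$, $0\le t\le R^{0.35}/2$. Summing over them,
$$|V-\bar u|^2+\sum|w-\bar u|^2=o(N).$$

We obtain (b) and (c) in this subsection, and (a) in the next.

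*The relevant old atoms.* Start from $\bar F\,\mathbb P$. Let $\mathcal O$ be the set of old atoms whose lines come within $R^{0.45}$ of the origin during $[0,R^{0.45}]$. Apply (3.1) and (3.5) with $g=L/100+|w|^2/8$. Outside a negligible event,
$$|\mathcal O|\le CN/L,\qquad\sum_{\mathcal O}|w|^2\le CN.$$
With radius $R^{0.62}$ and $g=(1+|w|^2)/8$, the same argument gives the sum in (b). That bound persists below, by conservation of energy.

*Confining the ball.* Put
$$\sigma(t)=\max\big\{\sigma_0,\ K(C_1S/t^2)^{1/3}\big\},\qquad H_t(n)=\max_{0\le s\le t}n\cdot Q(s).$$
Call $n$ *active* at time $t$ if $n\cdot Q(t)=H_t(n)$ and $V\cdot n\ge\sigma(t)$.

Up to time $R^{0.4}$ we change the rate of fresh collisions. At active normals, let unshadowed atoms arrive at rate $R^4\,(V-w)\cdot n\,dn\,dt$, with $w$ uniform in the half-ball
$$\{w\cdot n\le0,\ |w|\le\sigma(t)/K\}.$$
Call these atoms *absorbers*, and suppress all other arrivals.

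An absorber's line cannot have met the ball during $[0,t)$. By (3.2), the half-ball is shadowed at negative times on a set of volume at most $CSt^{-2}$. For $C_1$ large this is less than half of it.

Define
$$\Xi(t)=\int_0^t\!\int_{\rm active}V\cdot n\,dn\,ds,$$
and stop if $\Xi$ reaches $cR^{-2}$. While the ball stays within distance $R^{0.45}/2$ of the origin, $H_t$ is $R$-Lipschitz in $n$. A violation of the inequality
$$H_t(n)-H_s(n)\le\int_s^t\sigma+\tfrac1{10}\qquad(s\le t)\tag{4.2}$$
would therefore persist, with half the margin, on a cap of area of order $R^{-2}$. For small $c$ this cannot happen before stopping. So (4.2) holds, and
$$|Q(t)|\le C(\sigma_0t+R^{0.3}).\tag{4.3}$$
In particular only $\mathcal O$ and the absorbers collide.

An absorber created at time $s$ with normal $n$ leaves with $w\cdot n=V\cdot n\ge\sigma(s)$. Since $\sigma$ is nonincreasing, (4.2) keeps it at least $0.9$ ahead of the ball's centre in direction $n$. Any later collision thus increases $w\cdot n$. Its speed never falls below $\sigma(s)$.

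Its incoming speed was at most $\sigma(s)/K$. Conservation of energy then gives
$$\sum_{\rm absorbers}\sigma(s)^2\le CN .$$
So there are at most $CN/\sigma_0^2$ absorbers, and the total energy is at most $CN$.

The mean number of absorbers is at least $\frac12R^4\,\mathbb E\,\Xi$. Hence we stop with probability at most $1/2$. The logarithm of the Girsanov density is at most
$$\sum_{\rm absorbers}\big(6L+\sigma(s)^2/2K^2\big)+C\varepsilon SR^{0.4}\le C\gamma N .$$
So the event just described has true probability at least $e^{-C\gamma N}$.

*The inertia identity.* For each body, including the ball, put $y=x(t)-tw(t)$. This is constant in free flight. In a collision at time $t$ with impulse $J>0$, the sum $\sum|y|^2$ changes by $-2tJ$.

Let $t_i$ be the creation time of an absorber. For an atom of $\mathcal O$, let $t_i$ be the time when its initial line first enters the region $|x|\le C_2(\sigma_0t+R^{0.3})$, with $C_2$ large. In both cases, with $w_i$ the incoming velocity,
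$$|y_i(0)|\le C(\sigma_0+|w_i|)t_i+CR^{0.3},\qquad\sum_i(\sigma_0^2+|w_i|^2)\le CK^2N.$$

Let $\mathcal J(t)$ consist of the absorbers with $t_i\le t$ and the atoms of $\mathcal O$ with $t_i\le2t$. The sum of $t^{-2}\sum_{\mathcal J(t)}|y_i(0)|^2$ over dyadic $t\in[R^{0.35},R^{0.4}]$ is at most $CK^2N$. There are at least $cL$ such times. For one of them, $t_*$, monotonicity gives
$$|Q(t)-tV(t)|^2+\sum_{\mathcal J(t_*)}|y_i(t)|^2\le Ct_*^2K^2N/L\qquad(0\le t\le t_*).\tag{4.4}$$
We fix $t_*$ by the pigeonhole principle, and end the modification of rates at $t_*$.

Put $u=Q(t_*)/t_*$, and let $|\bar u-u|\le1$. Suppose that an old atom passes within $L+3$ of the path $Q(t_*)+(t-t_*)\bar u$ at some time $t\in[t_*,2t_*]$. Then it belongs to $\mathcal J(t_*)$, and
$$|w_i-\bar u|\le C\big(1+|y_i(t_*)|/t_*\big).$$
With (4.4), this gives (c). It also provides $s\ge1$, with $s^2=o(N)$, that bounds the speed of the ball on $[t_*/2,t_*]$ and the speeds of the old atoms within distance $L$ at time $t_*$.

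### 4.3 Opening a gap: end of the proof of Lemma 4.1

Under $\mathbb P$, the sum $\sum\log_+(1/\text{gap})$ has a bounded exponential moment of order $1/2$. So it is at most $CN$ at time $t_*$, outside a negligible event. As in §4.1, there is $a\in[a_0(\gamma),\gamma]$ such that the number $j$ of old atoms with gap at most $e^{-aN}$ satisfies $a(j+1)\le\gamma$. Put $\ell=e^{-aN}/R$.

*A push.* Let $J=C_3(j+1)$ with $C_3$ large, and $U=K's$ with $K'$ large depending on $J$. Choose a unit vector $e$. Condition on $J$ fresh atoms such that:

- their positions lie within $\ell$ of $-(1+3\ell)e$;
- their velocities lie within $U/10$ of $Ue+K''Ue^\perp$, where $e^\perp\perp e$ is a unit vector and $K''\gg\sqrt J$.

They approach faster than the ball has recently moved. By (3.2), the earlier past shadows only a vanishing fraction of them. Suppress all other arrivals during a window of length $100\ell/U$. The probability of all this is at least $e^{-C\gamma N}$.

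In this window only the $j+J$ atoms collide, and each normal is constant up to $R^C\ell$. Tangential velocities of atoms are constant to the same accuracy. Conservation of energy then bounds the speed of the ball, the speeds of the $j$ atoms and the normal speeds of the new atoms by $C\sqrt J\,U$.

The ball and the $j$ atoms absorb a momentum at most $C\sqrt{(j+1)J}\,U\le JU/10$. So some new atom keeps $w\cdot e\ge0.8U$ throughout. By non-penetration, the mean of $V\cdot e$ over the window is at least $0.7U$. By (B), there is a free flight of length $c_J\ell/U$ with $V\cdot e\ge U/2$.

During this flight the new atoms have relative speed at least $s$, because of their tangential motion. Each of the $j$ atoms either has relative speed at least $s$, or satisfies
$$|V-bn_i|\le3s\quad\text{for some }b,\tag{4.5}$$
where $n_i$ is its normal. The squared distance of an atom of the first kind has second derivative at least $2s^2$. So at some time in the flight, all atoms not satisfying (4.5) have gap at least $\ell^2/R$.

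*A second push.* By (4.5), the remaining normals are within an angle $C/K'$ of the line $\mathbb RV$. Repeat the push with $\ell'=\ell^2/R^3$, with $e'\perp V$, and with a speed bound $s'\le C_\gamma s$ that covers the first push. Put $U'=K's'$.

Now (4.5) would give
$$U'/2\le V\cdot e'\le3s'+C\sqrt J\,U'/K',$$
which is false for large $K'$. So at some time all gaps are at least $\ell'^2/R\ge2\mathfrak g$.

They remain at least $\mathfrak g$ for a time $\mathfrak g/R$. We fix $t_1$ on a grid of this mesh by the pigeonhole principle. The two pushes add or alter at most $C_\gamma$ atoms, of total energy $o(N)$. Declaring the new atoms special, (b) and (c) persist. ∎

By (4.1) we may replace $F$ by $F\circ\Phi_{-t_1}$. So from now on $\nu\le\bar F\,\mathbb P$.

### 4.4 Resampling the velocity

Up to $CN/L$ old atoms may still surround the ball. Steering past them with actual collisions would cost too much. We show instead that the local density of $\bar F\,\mathbb P$ is almost unchanged when $V$ is resampled.

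Put
$$r=T^{1/10},\qquad r'=r^{1/2},\qquad\varkappa=T^{-1/40}.$$
Let $\mathcal B_b$ be generated by $V$ and the atoms within distance $b$. The entropy of $\mathbb E[\bar F\mid\mathcal B_b]$ is nondecreasing in $b$ and at most $N$. By Pinsker's inequality, there is $r_*\in[r,2r]$ such that these conditional expectations are within $C(NR/r)^{1/2}$ in $L^1$ of
$$h=\mathbb E[\bar F\mid\mathcal B_{r_*}]$$
for all $|b-r_*|\le R$.

For typical configurations, the motion of the ball during $[-r',r']$ is determined by $\mathcal B_{r/2}$. For $|t|\le1$, the field $\Phi_t^{-1}\mathcal B_{r_*}$ lies between $\mathcal B_{r_*-R}$ and $\mathcal B_{r_*+R}$, up to a negligible event. With (4.1), this gives
$$\|h\circ\Phi_t-h\|_1\le\varkappa\qquad(|t|\le1).\tag{4.6}$$

Set
$$\theta=\gamma^3,\qquad U=\sqrt{\gamma N},\qquad\zeta=\mathfrak g^{14},\qquad\eta=\zeta^3,\qquad\ell_0=\eta^{10}.$$
Fix $\bar u$ with $|\bar u|\le C\sigma_0$. A configuration is *good* if all gaps are at least $R\ell_0/2$ and
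$$|V-\bar u|^2+\sum_{|x|\le L}|w-\bar u|^2\le C_4\theta N .$$
A *move* $\omega\mapsto\omega'$ lets the atoms fly freely for a time $t_0\ell_0/U$, displaces the ball by $\ell_0q$, and gives it a velocity $v'$. Here $t_0$ and $c_0$ are absolute constants, and $q$ is uniform in $\{|q|\le c_0\}$.

**Lemma 4.2.**
$$\mathbb E\iint\mathbf 1_{\{\omega,\,\omega'\text{ good}\}}\big(h(\omega)-h(\omega')\big)_+\,dq\,dv'\le e^{C\gamma N}\varkappa .$$

*Proof. Step 1: a move is realized by eight fast atoms.* Rescale lengths by $\ell_0$ and velocities by $U$. Let atom $i$ start at $(1+\ell_0g_i)n_i$ with velocity $Uw_i$. If the ball is at $\ell_0q$, the contact condition reads
$$g_i+n_i\cdot(tw_i-q)+O(\ell_0)=0.$$
It is smooth down to $\ell_0=0$, where the atoms act as planes.

A *pulse* along $e$ consists of three collisions:

1. An atom with normal $-e$ and velocity $e$ hits the ball at rest, and stops.
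2. The ball exchanges velocities with an atom of normal $e$ and velocity $-e$.
3. The ball hits the first atom again and stops at its initial position.

Both atoms leave with unit speed. Take two well separated pulses along $e_1$, followed by two along $e_2$, all within a time $t_0$. Near this reference experiment, the final state depends smoothly on all the data.

In the coordinate along its axis, a pulse only permutes trajectories, and returns its own trajectory to the ball. Tilting the normal of the second atom gives, to first order, an arbitrary transverse impulse. Every coordinate receives such impulses at two different times. So the map from the incoming atoms to the final pair $(q,v'/U)$ is a submersion.

Rotating the reference experiment, or multiplying all its velocities and gaps by a constant, preserves its final state. These operations vary the incoming or outgoing velocity of any given atom in all three directions.

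Apply the coarea formula on a small neighbourhood of the reference experiment. Good configurations have $|V|\le C\gamma U$. So for every good pair $(\omega,\omega')$:

- the inputs $z$ that realize the move have $m^{\otimes8}$-density at least $e^{-C\gamma N}$ with respect to $dq\,dv'$;
- on this fibre, in the rescaled variables, each incoming and each outgoing velocity has a bounded density;
- all these atoms approach and recede with normal speed at least $U/2$.

No other atom collides during the move. Thus $\omega+z$ evolves into $\omega'+z'$, where $z'$ are the outgoing atoms. This correspondence preserves $\mathbb P\otimes m^{\otimes8}$.

*Step 2: the eight atoms do not interact again.* Call $z$ *admissible* if its backward lines avoid the trajectory of $\omega$ on $[-r',0]$, and the forward lines of $z'$ avoid that of $\omega'$ on $[0,r']$. These two trajectories are constant along a fibre.

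For a time $L/CS$ only atoms initially within distance $L$ can collide. So in a typical good configuration the ball keeps a speed below $U/4$, and cannot reach the eight atoms. At later times, (3.2) with $b=3$ excludes a fraction at most $C(S/U)^3L^{-2}=o(1)$ of the fibre. Hence the admissible inputs still have density at least $e^{-C\gamma N}$.

Call $z$ *fully admissible* if the avoidance holds for all times, and $z'$ stays farther than $3r$ from the ball after time $r^3$. By (3.2), the inputs that are admissible but not fully admissible have measure at most $R^C(r'^{-2}+r^{-4})$.

*Step 3: outgoing atoms carry little information.* Let $\mathcal G_s$ be generated by the velocity and the atoms within distance $3r$ of the ball at all times $t\ge s$. The entropy of $\mathbb E[F\mid\mathcal G_s]$ is nonincreasing in $s$ and lies in $[0,N]$. Put $\tilde F=\mathbb E[\bar F\mid\mathcal G_{r^3}]$. Stationarity, Pinsker's inequality and averaging in time give
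$$\big\|\mathbb E[\bar F\mid\mathcal G_0]-\tilde F\big\|_1\le(2Nr^3/T)^{1/2}.\tag{4.7}$$
For fully admissible $z$ we have the exact identities
$$\bar F(\omega+z)=\bar F(\omega),\qquad\tilde F(\omega'+z')=\tilde F(\omega').$$

Let $\Gamma$ be the set of $(\omega,z)$ with $\omega,\omega'$ good, $z$ admissible and $h(\omega)>h(\omega')$. Up to a negligible set it is determined by $\mathcal B_{r_*+R}$, both before and after the move. Let $\Gamma'\subset\Gamma$ be its fully admissible part. Let $\Gamma''\supset\Gamma'$ be the part of $\Gamma$ where only the conditions on $z'$ are imposed. Up to a total error at most $\varkappa$,
$$\int_\Gamma h(\omega)\approx\int_{\Gamma'}\bar F(\omega+z)\approx\int_{\Gamma'}\bar F(\omega'+z')\le\int_{\Gamma''}\bar F(\omega'+z')\approx\int_{\Gamma''}\tilde F(\omega')\le\int_\Gamma\tilde F(\omega')\approx\int_\Gamma h(\omega').$$

The first approximation uses Step 2 and the choice of $r_*$. The second uses (4.1). The third uses (4.7), since membership of $\Gamma''$ is $\mathcal G_0$-measurable in the configuration $\omega'+z'$. The last uses (4.7) and the choice of $r_*$. Mecke's formula contributes only a factor $(CN)^8$, from choosing eight atoms near the ball. The lower bound on the fibres completes the proof. ∎

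### 4.5 Leaving the cluster

Let $\mathcal C$ be the event that $|V|\le1$, that there is no collision in $[-\tau,0]$, and that the following holds for at least $99\%$ of the test paths. Every atom whose line meets the test path has no collision in $[-r',0]$, and stays farther than $R^2$ from the ball during $[-r',-R^{10}]$. Up to a negligible event, $\mathcal C\in\mathcal B_{r/2}$.

**Lemma 4.3.** $\mathbb E[\bar F\mathbf 1_{\mathcal C}]\ge e^{-C\gamma N}$.

*Proof.* In $\nu$, replace the atoms beyond distance $r_*$ by independent Poisson ones. The resulting measure is at most $h\,\mathbb P$. We normalize it and use it as the initial law of an auxiliary chain.

Choose $\bar u$ uniformly in $\{|\bar u-u|\le1\}$, and $V_*$ uniformly in the unit ball. The *planned path* moves with velocity $\bar u$ for a time $\tau$, and then with velocity $V_*$ for a time $\tau$. Suppress all non-special lines that come within $L+2$ of it. This costs $e^{-o(N)}$.

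The chain alternates two steps:

- a move, with $v'$ drawn from the Gaussian density $k$ of mean $\bar u$ and covariance $\theta I$;
- a flight under the true dynamics, of independent duration uniform in $[\eta,2\eta]$.

On reaching time $\tau$, it makes a last move with $v'=V_*$. It then makes a flight of duration $\tau$, in steps of length at most $1$. There are at most $e^{C\gamma N}$ steps. The law of the chain is at most $e^{C\gamma N}$ times that of the unconditioned chain started from $h\,\mathbb P$ and averaged over $\bar u$.

Let $\mathcal I$ be the set of special atoms whose lines come within $L+2$ of the first part of the planned path. Let $\mathcal E$ be the kinetic energy of the ball and $\mathcal I$, in the frame $\bar u$.

By (3.2), a given line comes that close after time $t$ with probability at most $C(\sigma_0+|w|)L^2t^{-2}$. Together with (b) and (c), this shows that, with probability $1-o(1)$:

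- $|\mathcal I|\le CN/L$;
- the initial energy is $\mathcal E_0=o(N)$;
- no special line comes within $L+2$ during $[\tau/2,\tau]$.

We stop the chain at the first failure of any of the bounds established below, and show that this is unlikely.

*Step 1: domination.* At each step, kill the chain with probability $(1-h(\omega')/h(\omega))_+$. Give a move the weight
$$\frac{k(V)\,\mathcal M(v')}{\mathcal M(V)\,k'(v')},$$
where $k'$ is the density from which $v'$ was drawn. Flights have weight $1$. Let $e^Y$ be the product of the weights.

The weighted kernels map $\mathbb P$ to a measure at most $\mathbb P$. By induction, for the chain started from $h\,\mathbb P$, the surviving law weighted by $e^Y$ is at most $h\,\mathbb P$ at every step. In particular, our chain has $Y\le N$ throughout, except with probability $o(1)$.

Before the last move, conservation of energy and momentum during flights gives
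$$Y=(\theta^{-1}-1)(\mathcal E-\mathcal E_0)-\bar u\cdot\Delta P,\qquad|\bar u\cdot\Delta P|\le CK\sqrt N\big(\sqrt{\mathcal E}+\sqrt{\mathcal E_0}\big).$$
Here $\Delta P$ is the change of momentum of the ball and $\mathcal I$. So $Y\le N$ implies $\mathcal E\le C\theta N$, and then $Y\ge-C\gamma N$.

With probability $1-o(1)$, every draw satisfies $|v'-\bar u|^2\le\theta N$. For $C_4$ large, the energy condition for goodness thus holds before and after each move. The last move has weight $e^{-o(N)}$ or more with probability $1-o(1)$, because the preceding flight will be free of collisions.

It follows that the surviving law is at most $e^{C\gamma N}h\,\mathbb P$ at every step. As long as the gaps are at least $R\ell_0$, Lemma 4.2 and (4.6) bound the total probability of killing by $e^{C\gamma N}\varkappa=o(1)$.

*Step 2: the ball follows the planned path.* Write $\prec$ for inequalities up to a power of $R$, and use the frame of the planned path. Suppose that $|Q|\le\zeta$.

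For every atom, $x\cdot w$ is nondecreasing, and a collision of impulse $J$ increases it by at least $J/2$. So the total impulse exchanged is $\prec1$. The displacement $Q$ is the sum of:

- a centred random walk of variance $\prec\eta$;
- displacements during moves, of total size $\prec\ell_0/\eta$;
- collision corrections, of total size $\prec\eta$.

Since $\eta=\zeta^3$, the bound $|Q|\le\zeta$ persists with probability $1-o(1)$.

Let $\mathfrak a=|x\wedge w|$ be the initial angular momentum of an atom in this frame. Since $|x|\ge1$ and $\bar u$ is random,
$$\operatorname{Prob}(\mathfrak a\le b)\le Cb^2.\tag{4.8}$$
So $\mathfrak a\ge\mathfrak g$ for all atoms of $\mathcal I$, with probability $1-o(1)$. Collisions change the angular momentum by $\prec\zeta$. The function $|x|^2$ is convex, with second derivative at least $2|w|^2$. Hence each atom visits the *zone* $|x|\le1+2\zeta$ at most once, and for a time $\prec\sqrt\zeta/\mathfrak g=\mathfrak g^6$.

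With probability $1-o(1)$, any two atoms simultaneously in the zone are within $\mathfrak g$ of each other. Indeed, otherwise the planned centre would lie in two spherical shells, of thickness $\prec\mathfrak g^6$, whose centres are at least $\mathfrak g/2$ apart. Their intersection has volume $\prec\mathfrak g^{11}$. By (a), this can only happen at a time at least $\mathfrak g/CS$, when the planned centre has density $\prec\mathfrak g^{-3}$. A union bound over pairs and over a time grid of mesh $\mathfrak g^6$ gives probability $\prec\mathfrak g^2$.

*Step 3: the gaps stay large enough.* In one flight, all relevant normals are within $C\mathfrak g$ of a single vector $n$. For an atom $i$ of the zone, the function $|x_i-Q|^2$ is then convex, with second derivative at least $2|w_i-V|^2$.

While $|w_i-V|\ge\eta^2$, the times at which its gap is below $R\ell_0$ have measure $\prec\eta^3$. The flight ends at such a time with probability $\prec\eta^2$. This is summable over all steps.

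It remains to exclude $|w_i-V|<\eta^2$. Before any collision in the flight, this has probability $\prec\eta^6$. After a collision, it forces the drawn velocity into the set
$$E_i=\big\{v':\ \text{a collision occurs in the flight},\ |(v'-w_i)^\perp|\le\sqrt{\mathfrak g}\big\},$$
because components perpendicular to $n$ change only by $\prec\mathfrak g$.

Translate $E_i$ by $n/N+y$, where $y\perp n$ and $|y|\le1/N$. If the first collision occurred at time $t$, free motion with the translated velocity would penetrate that atom to a depth at least $t/2N$. So the true flight exchanges an impulse of at least $1/4N$.

There are at least $c/(N\sqrt{\mathfrak g})$ disjoint translates. They have comparable Gaussian measure on $\{|v'-\bar u|^2\le\theta N\}$. Therefore
$$\operatorname{Prob}(E_i)\prec\sqrt{\mathfrak g}\ \operatorname{Prob}(\text{the impulse in this flight is at least }1/4N).$$
The total impulse is $\prec1$. Summing over steps and atoms gives $\prec\sqrt{\mathfrak g}$. So the gap condition holds throughout, with probability $1-o(1)$.

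*Step 4: the final state lies in $\mathcal C$.* Let $d_i$ be the distance of a special atom from the ball at the last move. The ray with velocity $V_*$ comes within distance $2$ of that atom with probability at most
$$C\min\{1,(1+|w_i|)^2/d_i^2\}.$$

For an atom that has not been hit, averaging over $\bar u$ bounds this by $C(1+|w_i|^2)\tau^{-2}$. An atom that has been hit left the zone during the first half of the run. It satisfies $d_i\ge c\tau|w_i-\bar u|\ge c'\tau\mathfrak a_i$. By (4.8), the mean of the bound is then at most $L^C\tau^{-2}$.

The second leg of the test path contains the random offset $(\tau+t_a)V_*$. So it meets a given special atom with probability at most $C(1+|w_i|)\tau^{-2}$.

By (b), all these probabilities sum to at most $L^CNR^{0.12}\tau^{-2}=o(1)$. Thus the last flight is free, and special atoms avoid a fraction $1-o(1)$ of the test paths.

Finally consider the non-special atoms, which have not influenced the motion of the chain. Evolve the final configuration backwards under the true dynamics. By Step 1 its speeds are typical, with probability $1-o(1)$. Until an atom first collides, this backward trajectory does not depend on it.

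We can therefore apply Mecke's formula, with the trajectory stopped at its first atypical speed. By Lemma 3.1, the mean number of non-special atoms that meet the test path and violate the condition in $\mathcal C$ is at most
$$C\varepsilon S/\tau+C\tau SR^{4}R^{-20}=o(1).$$

So the chain survives and ends in $\mathcal C$ with probability at least $1/2$. Its surviving law is at most $e^{C\gamma N}h\,\mathbb P$, and $h$ agrees with $\bar F$ on $\mathcal B_{r/2}$. The lemma follows. ∎

### 4.6 End of the proof of Proposition 3.7

The event $\mathcal C$ does not see atoms whose last collision occurred before time $-r'$. Say that an atom *returns* at time $t$ if:

- its last collision occurred before $t-r'$;
- it is within $R^2$ of the ball at time $t$;
- it was farther than $R^2$ throughout $[t-r',t-R^{10}]$.

A typical configuration in $\mathcal C$, with no atom returning at time $0$, satisfies (C1) and (C2).

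Consider a window $[a,a+r'/2]$. In it, each atom returns during a set of times of diameter at most $R^{10}$. Such an atom is old at time $a$, with age at least $r'/2$.

Take a grid of mesh $b=r'^{2/3}$ in space and time, relative to the ball at time $a$. By (3.1) and (3.4), at most $R^C$ atoms of that age lie within $CSb$ of any given grid point at its grid time, since the compensator is at most $CS(Sb)^3r'^{-2}\le R^C$. Outside an event of probability $e^{-5N}$, this holds for all relevant grid points and all windows covering $[0,T]$.

The ball passes through $O(r'^{1/3})$ time layers of the grid in each window. So at most $R^Cr'^{1/3}$ atoms return in it. Averaging in time, the $\bar F\,\mathbb P$-probability of a return at time $0$ is at most $R^Cr'^{-2/3}\le\varkappa$.

The failure of (C3) is negligible. Together with Lemma 4.3 and (4.1), this shows that the clean pasts have mass at least
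$$e^{-C\gamma N}-3\varkappa\ge e^{-\delta N},$$
because $\gamma$ is much smaller than $\delta$. With §4.1, this proves Proposition 3.7. ∎

## 5. Outlook on the long-time behaviour

Section 5 of [18] considers the density $\mu\varepsilon^{-2}M_\varepsilon$, the time $M_\varepsilon t$ and the annihilation probability $\alpha M_\varepsilon^{-s}$, with $M_\varepsilon\to\infty$. After a change of units this is our model, with $\varepsilon$ replaced by $\mu\varepsilon M_\varepsilon$. Theorem 2.2 therefore applies under the sole condition $\varepsilon M_\varepsilon\to0$, that is, whenever the volume fraction vanishes.

For $s=2$ and $t>0$, the density converges in $L^1$ to $\varrho\mathcal M$, where
$$\partial_t\varrho+\alpha\mu\bar\lambda\varrho=(D/\mu)\Delta\varrho .$$
So the loss term is constant for hard spheres as well. For $s>2$ the limit is the heat equation. For $s<2$ and $\alpha>0$ the surviving mass tends to zero.

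We have not obtained a rate in Theorem 2.1. The theorem controls absolute errors, so it does not describe the particle conditioned on survival when survival is exponentially unlikely. The proof uses the invariance of the Maxwellian background throughout, and the decay $|t-s|^{-3}$ in (3.3). It does not cover non-Maxwellian backgrounds or the planar gas.
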